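\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Sym}{{\rm Sym}}
\newcommand{\ep}{\epsilon}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\centerline{\bf Schensted's Theorem and a polynomial bound}

\centerline{\bf for the Shirshov height}

\bigskip

\centerline{Claude. Autonomous unpublished manuscript}

\bigskip\bigskip

\centerline{\bf Abstract}

\medskip

We prove that an associative algebra with $l$ generators and a polynomial identity of degree $n\geq 2$ has Shirshov height less than $2000\,l\,n^5\log_2 n$. This replaces the bound $l\,n^{O(\log n)}$ of Belov and Kharitonov, \cite{BK}, by a polynomial one. The result holds over any field and, for monic multilinear identities, over any commutative ring.

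\section{Introduction}

The size of the bound in Shirshov's Height Theorem, \cite{Shirshov}, has been studied in a number of papers, among them \cite{Belov} and \cite{BK}. The second of these contains an account of the history.

Our algebras are associative and need not have an identity element. Let $n\geq 2$ and let $A$ be an algebra, generated by $l$ elements, which satisfies an identity
\begin{equation}\label{id}
y_1y_2\cdots y_n=\sum_{1\neq\sigma\in\Sym(n)}\alpha_\sigma\, y_{\sigma(1)}y_{\sigma(2)}\cdots y_{\sigma(n)}
\end{equation}
with scalar coefficients $\alpha_\sigma$. Over a field, any non-zero polynomial identity of degree $n$ has a consequence of this form. A word has \emph{height at most $h$} if it can be written $u_1^{e_1}\cdots u_g^{e_g}$, where $g\leq h$ and each $u_i$ is a word of length less than $n$. Shirshov proved in 1957 that $A$ is spanned by words in the generators whose height is bounded in terms of $l$ and $n$. We write $H(l,n)$ for the least bound valid for all such $A$.

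Belov, \cite{Belov}, gave a bound for $H(l,n)$ which is exponential in $n$. The best earlier bound known to us is that of Belov and Kharitonov, \cite{BK}, which has the form $l\,n^{O(\log n)}$. Generic matrices give a lower bound of order $ln^2$. This left the problem of whether $H(l,n)$ is bounded by a polynomial. For the related problem of the nilpotency index of an algebra with the identity $y^n=0$, polynomial bounds are due to Razmyslov, \cite{Raz}, in characteristic zero and to Domokos, \cite{Domokos}, over infinite fields. These come from the invariant theory of matrices and concern that particular identity. Here we settle the problem for an arbitrary identity, by showing that
$$H(l,n)<2000\,l\,n^5\log_2 n.$$

The method is modelled on an argument of Donkin, \cite[Lemma 2.5 and Proposition 2.8]{Donkin}, for factor rings of the group algebra of a symmetric group. In that argument a relation is applied along monotone subsequences, so that one of its terms is extreme in a suitable order, and the elements which survive are counted by means of their Robinson-Schensted shapes. Earlier arguments in the same spirit are Latyshev's bound for codimensions, \cite{Latyshev}, and Sturmfels' treatment of determinantal ideals, \cite{Sturmfels}.

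The estimates of \cite{Belov} and \cite{BK} use only the lexicographic order on words. We use two orders. One is designed to make the surviving words easy to count, and it gives an upper bound for the dimension of a certain space. The other is the lexicographic order: a word which cannot be reduced in this order, and which has many different factors, gives many linearly independent elements of the same space. So such a word has few factors, and from this it follows that its height is small. This is carried out, over a field, in Section 2.

In Section 3 we pass to commutative base rings, draw some consequences for the Kurosh problem, and recall the lower bound.

\section{Spanning sets and height}

Throughout this section $F$ is a field, and we fix $l\geq 1$, $n\geq 2$ and an identity (\ref{id}) with coefficients in $F$. For a word $w$ we write $|w|$ for its length. A \emph{factor} of $w$ is a word formed by consecutive letters of $w$. Words of equal length in an ordered alphabet are compared lexicographically, unless we say otherwise.

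We fix, for the moment, positive integers $j$ and $k$. We use the letters $x_1<\cdots<x_l$ together with further letters $z_0<z_1<\cdots<z_j$, which we call \emph{markers}. Let $B$ be the free $F$-algebra on all these letters, modulo the ideal generated by all instances of (\ref{id}).

By a \emph{framed word} we mean a word
$$w=z_{\pi(0)}\,s_1\,z_{\pi(1)}\,s_2\cdots s_j\,z_{\pi(j)},$$
where $s_1,\ldots,s_j$ are words of length $k$ in $x_1,\ldots,x_l$, and $\pi$ is a permutation of $\{0,1,\ldots,j\}$ fixing $0$ and $j$. We write $V(j,k)$ for the subspace of $B$ spanned by the framed words.

The \emph{segments} of $w$ are the $j$ words $z_{\pi(t-1)}s_tz_{\pi(t)}$, $1\leq t\leq j$. A framed word is determined by its set of segments, since we may start at $z_0$ and follow the markers. We number the letters of a segment $c=c_0c_1\ldots c_{k+1}$ from $0$. For $0\leq i\leq k$ we call $c_0\ldots c_i$ the \emph{$i$-head} of $c$ and $c_{i+1}\ldots c_{k+1}$ its \emph{$i$-tail}. Two $i$-tails are compared at the first place where they differ, and two $i$-heads at the \emph{last} place where they differ.

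The $i$-heads of the segments of $w$ begin with different markers, so they are distinct. Likewise the $i$-tails are distinct. We arrange the segments of $w$ in increasing order of their $i$-heads, and write $U_i(w)$ for the resulting sequence of $i$-tails. We say that $w$ is \emph{narrow} if none of $U_0(w),\ldots,U_k(w)$ has a decreasing subsequence of length $n+1$.

\begin{example}
Take $j=3$, $k=2$ and $w=z_0x_2x_1z_2x_1x_1z_1x_1x_2z_3$. The $1$-heads are $z_1x_1<z_2x_1<z_0x_2$, and we have
$$U_0(w)=(x_2x_1z_2,\ x_1x_2z_3,\ x_1x_1z_1),\qquad U_1(w)=(x_2z_3,\ x_1z_1,\ x_1z_2).$$
\end{example}

\begin{lemma}\label{span}
The space $V(j,k)$ is spanned by the narrow framed words.
\end{lemma}

\begin{proof}
We give the letters the values $\theta(x_a)=a$ and $\theta(z_b)=b$, and put $\ep=1/(l+j+1)$. For any word $c$, with letters $c_p$, we define
$$E(c)=\sum_{p<q}\ep^{\,q-p}\,\theta(c_p)\theta(c_q).$$
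If $c$ is a segment with $i$-head $u$ and $i$-tail $v$ then
\begin{equation}\label{energy}
E(c)=E(u)+E(v)+L(u)R(v),
\end{equation}
where $L(u)=\sum_{p\leq i}\ep^{\,i-p}\theta(c_p)$ and $R(v)=\sum_{q>i}\ep^{\,q-i}\theta(c_q)$. The values of $\theta$ are digits in base $1/\ep$. Hence $L$ is a strictly increasing function on $i$-heads and $R$ is a strictly increasing function on $i$-tails.

We define the \emph{weight} of a framed word to be the sum of $E(c)$ over its segments $c$. There are finitely many framed words. It is therefore enough to write a framed word $w$ which is not narrow as a linear combination, in $B$, of framed words of greater weight.

For some $i$ there are $n+1$ segments of $w$ whose $i$-heads and $i$-tails are oppositely ordered. We write these as $u_1v_1,\ldots,u_{n+1}v_{n+1}$, in the order in which they occur in $w$, where $u_r$ is the $i$-head and $v_r$ is the $i$-tail. Cutting $w$ between $u_r$ and $v_r$, for each $r$, gives a factorisation
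$$w=W_0W_1\cdots W_nW_{n+1}$$
into non-empty words, in which $W_{r-1}$ ends with $u_r$ and $W_r$ begins with $v_r$. By (\ref{id}) we have $w=\sum_{\sigma\neq 1}\alpha_\sigma w^\sigma$ in $B$, where
$$w^\sigma=W_0W_{\sigma(1)}\cdots W_{\sigma(n)}W_{n+1}.$$

Put $\sigma(0)=0$ and $\sigma(n+1)=n+1$. All the cuts were made at the same place $i$ in their segments, so $w^\sigma$ is a framed word. Its segments are the uncut segments of $w$ together with
$$u_{\sigma(r-1)+1}\,v_{\sigma(r)},\qquad 1\leq r\leq n+1.$$
Thus the same heads are matched with the same tails. The matching is the original one only if $\sigma(r)=\sigma(r-1)+1$ for all $r$, that is, only if $\sigma=1$.

The numbers $L(u_r)$ are distinct, as are the numbers $R(v_r)$, and they are oppositely ordered. By the rearrangement inequality, every other matching gives a sum of products strictly greater than $\sum_r L(u_r)R(v_r)$. So, by (\ref{energy}), the weight of $w^\sigma$ exceeds that of $w$ for every $\sigma\neq 1$.
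\end{proof}

To count the narrow words we recall some standard facts. For a sequence $U$ in an ordered alphabet we write $P(U)$ and $Q(U)$ for its insertion and recording tableaux. These have the same shape and together determine $U$. By Schensted's Theorem, \cite[Theorem 2]{Schensted}, the number of rows is the greatest length of a strictly decreasing subsequence of $U$. Tableaux have an associative product, which satisfies $P(UU')=P(U)\cdot P(U')$.

Let $\mu=(\mu^1,\ldots,\mu^l)$ be a sequence of partitions, some possibly empty. We write $c^\lambda_\mu$ for the coefficient of the Schur function $s_\lambda$ in $s_{\mu^1}\cdots s_{\mu^l}$.

\medskip

(a) {\sl If $Y$ is an interval of the alphabet then the skew tableau formed by the entries of $P(U)$ lying in $Y$ rectifies to $P(U')$, where $U'$ is the subsequence of terms of $U$ lying in $Y$.}

\medskip

(b) {\sl A tableau of shape $\lambda$ has exactly $c^\lambda_\mu$ factorisations $T_1\cdots T_l$ in which each $T_a$ has shape $\mu^a$.}

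\medskip

(c) {\sl Let the alphabet be the union of intervals $Y_1<\cdots<Y_l$, and let $T_a$ be a tableau of shape $\mu^a$ with entries in $Y_a$, for $1\leq a\leq l$. There are exactly $c^\lambda_\mu$ tableaux of shape $\lambda$ in which, for each $a$, the entries lying in $Y_a$ rectify to $T_a$.}

\medskip

For (a) see \cite[Section 3.2]{Fulton}. Statements (b) and (c) follow by induction on $l$ from two forms of the Littlewood-Richardson rule, \cite[Sections 5.1 and 5.2]{Fulton}. Namely, the coefficient of $s_\lambda$ in $s_\beta s_\gamma$ is the number of factorisations of a given tableau of shape $\lambda$ into tableaux of shapes $\beta$ and $\gamma$. It is also the number of skew tableaux of shape $\lambda/\beta$ which rectify to a given tableau of shape $\gamma$.

\begin{lemma}\label{count}
The number of narrow framed words is at most
$$n^{2j}\binom{j+ln^2-1}{j}^{k}.$$
\end{lemma}

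\begin{proof}
For $0\leq i\leq k$ let $\mathcal P_i$ be the set of tableaux $P(U_i(w))$, with $w$ narrow. Each of these has $j$ boxes and at most $n$ rows.

A standard tableau is determined by the row in which each entry lies, so there are at most $n^j$ standard tableaux with $j$ boxes and at most $n$ rows. The terms of $U_k(w)$ are $z_1,\ldots,z_j$ in some order, and hence $|\mathcal P_k|\leq n^j$. The $0$-heads of any framed word are $z_0,\ldots,z_{j-1}$, so $U_0(w)$ determines the set of segments and therefore $w$. For $w$ narrow there are at most $n^j$ possibilities for $Q(U_0(w))$, so the number of narrow words is at most $n^j|\mathcal P_0|$. It remains to show that
\begin{equation}\label{step}
|\mathcal P_{i-1}|\leq \binom{j+ln^2-1}{j}\,|\mathcal P_i|,\qquad 1\leq i\leq k.
\end{equation}

Let $w$ be narrow. For $1\leq a\leq l$ let $S_a$ be the subsequence of $U_i(w)$ which comes from the segments $c$ with $c_i=x_a$, and put $T_a=P(S_a)$. Each $T_a$ has at most $n$ rows. Since heads are compared from the right we have $U_i(w)=S_1\cdots S_l$, and so
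$$P(U_i(w))=T_1\cdots T_l.$$

On the segments with $c_i=x_a$, the order by $i$-heads agrees with the order by $(i-1)$-heads. Hence the subsequence of terms of $U_{i-1}(w)$ which begin with $x_a$ is obtained from $S_a$ by prefixing $x_a$ to every term. The possible $(i-1)$-tails beginning with $x_a$ form an interval $Y_a$ in the set of all possible $(i-1)$-tails. By (a), the entries of $P(U_{i-1}(w))$ lying in $Y_a$ rectify to $T_a$, with $x_a$ prefixed to every entry.

Now fix $T\in\mathcal P_i$, of shape $\lambda$. We choose first the factorisation $T=T_1\cdots T_l$ and then the tableau $P(U_{i-1}(w))$. By (b) and (c), the number of tableaux $P(U_{i-1}(w))$ with $w$ narrow and $P(U_i(w))=T$ is at most
\begin{equation}\label{sum}
\sum_\mu c^\lambda_\mu\sum_\nu c^\nu_\mu .
\end{equation}
Here $\nu$ and all the $\mu^a$ have at most $n$ parts, and $|\mu^1|+\cdots+|\mu^l|=j$.

For a partition $\beta$ with at most $n$ parts let $d_\beta=s_\beta(1,\ldots,1)$, with $n$ arguments. This is a positive integer, and so
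$$c^\lambda_\mu\leq\sum_\nu c^\nu_\mu\leq\sum_\nu c^\nu_\mu d_\nu=d_{\mu^1}\cdots d_{\mu^l}.$$
Thus (\ref{sum}) is at most $\sum_\mu (d_{\mu^1}\cdots d_{\mu^l})^2$. By the Cauchy identity we have $\sum_\beta d_\beta^2q^{|\beta|}=(1-q)^{-n^2}$, so this sum is the coefficient of $q^j$ in $(1-q)^{-ln^2}$. This proves (\ref{step}).
\end{proof}

Now let $A$ be an $F$-algebra which is generated by $a_1,\ldots,a_l$ and satisfies (\ref{id}). A non-empty word in $x_1,\ldots,x_l$ has a \emph{value} in $A$, obtained by replacing each $x_i$ by $a_i$. We call the word \emph{irreducible} if its value is not in the span of the values of the smaller words of the same length. The value of any word lies in the span of the values of the irreducible words of the same length.

For a word $w$ we write $\Sigma_{j,k}(w)$ for the set of sequences $s=(s_1,\ldots,s_j)$ of words of length $k$ such that
$$w=g_0s_1g_1s_2\cdots s_jg_j$$
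for some non-empty words $g_0,\ldots,g_j$.

\begin{lemma}\label{indep}
If $w$ is irreducible then $|\Sigma_{j,k}(w)|\leq\dim V(j,k)$.
\end{lemma}

\begin{proof}
For $s\in\Sigma_{j,k}(w)$ put $[s]=z_0s_1z_1\cdots s_jz_j\in V(j,k)$. We claim that these elements are linearly independent. If not, take a non-trivial relation among them. Of the sequences occurring with non-zero coefficient, let $s$ be the one for which the word $s_1\cdots s_j$ is greatest. Then $[s]$ is a linear combination of elements $[s']$ with $s'_1\cdots s'_j<s_1\cdots s_j$.

We write $w=g_0s_1g_1\cdots s_jg_j$. Since $A$ satisfies (\ref{id}), there is a homomorphism $B\to A$ which takes each $x_i$ to $a_i$ and each $z_b$ to the value of $g_b$. It expresses the value of $w$ as a linear combination of the values of the words $g_0s'_1g_1\cdots s'_jg_j$. These have the same length as $w$ and are smaller than $w$, which is impossible.
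\end{proof}

We now compare the two estimates.

\begin{proposition}\label{factors}
Let $k\geq 2$. The number of distinct factors of length $k$ of an irreducible word is at most
$$l\,n^2k\,(4n^2+k)\,\lceil\log_2 2k\rceil.$$
\end{proposition}

\begin{proof}
Put $t=\lceil\log_2 2k\rceil$, $m=ln^2$ and $j=tkm$. We have $t\geq 2$ and $2\leq k\leq 2^{t-1}$, so that
$$tk+1\leq (t+\tfrac12)k\leq \tfrac58\,2^t\cdot 2^{t-1}<4^t/{\rm e}.$$
Hence
$$\binom{j+m-1}{j}\leq\binom{j+m}{m}\leq ({\rm e}(tk+1))^m\leq 4^{tm},$$
and Lemmas \ref{span} and \ref{count} give $\dim V(j,k)\leq(4n^2)^j$.

Let $w$ be irreducible, with $N$ distinct factors of length $k$, and put $M=N-2-(j-1)k$. We claim that $M\leq 4n^2j$. We may suppose that $M\geq j$. Choose $N-2$ of the factors, none of them a prefix or a suffix of $w$, and choose one occurrence of each. Let these start at the positions $p_1<\cdots<p_{N-2}$.

There are $\binom{M}{j}$ ways to select $j$ of the indices $1,\ldots,N-2$ so that any two differ by at least $k+1$. For each selection the corresponding occurrences are disjoint and are separated by non-empty words, so they give an element of $\Sigma_{j,k}(w)$. Different selections give different elements, because the chosen factors are distinct. By Lemma \ref{indep},
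$$(M/j)^j\leq\binom{M}{j}\leq (4n^2)^j,$$
which proves the claim. Since $k\geq 2$ we get $N\leq j(4n^2+k)$.
\end{proof}

The passage from factors to height follows classical lines, compare \cite{Belov} and \cite{BK}. From now on we number the letters $w_1,w_2,\ldots$ of a word $w$ from $1$, and write $w[p,q]$ for $w_p\ldots w_q$. A positive integer $q$ is a \emph{period} of $w$ if $w_p=w_{p+q}$ whenever both letters are defined. We call $w$ \emph{periodic} if it has a period less than $n$. A word of length less than $n$ is periodic, and so is any factor of a periodic word. A periodic word has the form $u^eu'$, with $|u|<n$ and $u'$ a prefix of $u$, so it has height at most $2$.

The next lemma is a finite form of a theorem of Morse and Hedlund, \cite{MH}.

\begin{lemma}\label{morse}
Let $y$ be a word of length $5n$ with fewer than $n$ distinct factors of length $n$. Then $y[n,4n+1]$ is periodic.
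\end{lemma}

\begin{proof}
Let $I=\{1,\ldots,4n+1\}$. For $0\leq r\leq n$ let $f_r$ be the number of distinct factors of length $r$ starting at positions in $I$. Then $1=f_0\leq f_1\leq\cdots\leq f_n<n$, so $f_r=f_{r+1}$ for some $r<n$. Thus if the factors of length $r$ at two positions in $I$ agree then so do the factors of length $r+1$.

There are positions $p<p+q\leq n$ at which the factors of length $n$ agree. By induction on $p'$, the factors of length $r+1$ at $p'$ and $p'+q$ agree whenever $p'\geq p$ and $p'+q\in I$. Hence $y[p,4n+1]$ has the period $q<n$.
\end{proof}

\begin{lemma}\label{repeat}
Let $y$ be a word of length $5n$ such that $y[n,4n+1]$ is not periodic. Then $y$ occurs at most $5(n-1)$ times as a factor of an irreducible word.
\end{lemma}

\begin{proof}
Suppose that $y$ occurs $5(n-1)+1$ times in $w$. Since $y$ is not periodic, the starting positions of any two occurrences differ by at least $n$. Taking every fifth one we get $n$ disjoint occurrences.

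By Lemma \ref{morse}, $y$ has factors $b_1>\cdots>b_n$ of length $n$. We cut $w$ just before a copy of $b_r$ in the $r$th of the disjoint occurrences, for $1\leq r\leq n$. This gives $w=W_0W_1\cdots W_n$, where $W_r$ begins with $b_r$ and $W_0$ may be empty. For $\sigma\neq1$, the least $r$ moved by $\sigma$ satisfies $\sigma(r)>r$, and so $W_0W_{\sigma(1)}\cdots W_{\sigma(n)}<w$. By (\ref{id}), $w$ is not irreducible.
\end{proof}

\begin{lemma}\label{height}
An irreducible word with $N$ distinct factors of length $5n$ has height at most $10N+22$.
\end{lemma}

\begin{proof}
We write the word as $w=v_1\cdots v_h$, where each $v_r$ is the longest periodic prefix of $v_r\cdots v_h$. Then $w$ has height at most $2h$, and we must show that $h\leq 5N+11$.

Put $e_r=|v_1\cdots v_r|$. For $r<h$ we have $|v_r|\geq n-1$. Hence at most $7$ of the indices $r<h$ have $e_r<4n$, and at most $3$ have $e_r>|w|-2n$. We call the other indices $r<h$ \emph{inner}. There are at least $h-11$ of them.

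Let $r$ be inner and put $e=e_r$. We claim that the factor $b=w[e-2n+2,e+1]$ is not periodic. Suppose that it has a period $q'<n$. If $|v_r|<2n$ then $v_rw_{e+1}$ is a factor of $b$ and so is periodic, contrary to the choice of $v_r$. Otherwise the positions $e-2n+2,\ldots,e$ lie in $v_r$. If $q<n$ is a period of $v_r$ then
$$w_{e+1}=w_{e+1-q'}=w_{e+1-q'-q}=w_{e+1-q},$$
and again $v_rw_{e+1}$ is periodic. This proves the claim.

Let $p$ be one of the $n-1$ integers with $e-4n<p<e-3n$. Then the factor $y=w[p,p+5n-1]$ is defined, and $y[n,4n+1]=w[p+n-1,p+4n]$ contains $b$. So Lemma \ref{repeat} applies to $y$. Different inner indices give disjoint sets of integers $p$, since the corresponding $e_r$ differ by at least $n-1$. We have found at least $(h-11)(n-1)$ positions $p$, and any one word $y$ arises from at most $5(n-1)$ of them. Hence $h-11\leq 5N$.
\end{proof}

\begin{theorem}\label{main}
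Let $A$ be an algebra over a field, generated by $l$ elements and satisfying an identity (\ref{id}) of degree $n\geq 2$. Then every irreducible word has height less than $2000\,l\,n^5\log_2n$. In particular $A$ is spanned by the values of words of such height.
\end{theorem}

\begin{proof}
We apply Proposition \ref{factors} with $k=5n$. Since $n\geq 2$ we have $4n^2+5n\leq \frac{13}{2}n^2$ and $\lceil\log_2 10n\rceil\leq 6\log_2n$. So an irreducible word has at most $195\,l\,n^5\log_2 n$ distinct factors of length $5n$. By Lemma \ref{height} its height is at most $1950\,l\,n^5\log_2n+22$, and the result follows.
\end{proof}

\begin{remark}
A word is called $n$-divisible if it can be written $W_0W_1\cdots W_n$ with $W_1>\cdots>W_n$, each comparison being decided at a letter where the two words differ. Irreducible words are not $n$-divisible, and the bound of \cite{BK} holds for every word which is not $n$-divisible. Lemma \ref{indep} uses irreducibility in full. Thus we have not shown that the height of this larger class of words is polynomially bounded, and we leave that purely combinatorial question open.
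\end{remark}

\section{Complements: Base Rings, the Kurosh Problem, Lower Bounds}

In this section we put $H=2000\,l\,n^5\log_2n$.

\bigskip

\noindent{\bf Base Rings}

\bigskip

The dimension argument of Section 2 needs a field, but the spanning property carries over to any commutative ring.

\begin{theorem}\label{ring}
Let $K$ be a commutative ring with identity. Let $A$ be a $K$-algebra, generated by $l$ elements and satisfying an identity (\ref{id}) with coefficients in $K$. Then the value of any word is a $K$-linear combination of the values of words of the same length and of height less than $H$.
\end{theorem}

\begin{proof}
Fix a length $m$, and let $C_K$ be the free $K$-module on the words of length $m$ in $x_1,\ldots,x_l$. Let $D_K$ be the submodule spanned by the words of height less than $H$ and by all elements
$$W_0W_1\cdots W_nW_{n+1}-\sum_{\sigma\neq1}\alpha_\sigma W_0W_{\sigma(1)}\cdots W_{\sigma(n)}W_{n+1},$$
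where the $W_r$ are words of total length $m$ and $W_1,\ldots,W_n$ are non-empty. It is enough to show that $C_K/D_K=0$.

Let $F$ be the residue field of a maximal ideal of $K$. Then $F\otimes_K(C_K/D_K)$ is $C_F/D_F$, defined in the same way from the images of the $\alpha_\sigma$. Since (\ref{id}) is multilinear, the displayed elements span the degree $m$ part of the ideal of its consequences in the free $F$-algebra on $x_1,\ldots,x_l$. Applying Theorem \ref{main} to the quotient by this ideal we get $C_F/D_F=0$. As $C_K/D_K$ is finitely generated, Nakayama's Lemma shows that it vanishes at every maximal ideal, and so is zero.
\end{proof}

\bigskip

\noindent{\bf The Kurosh Problem}

\bigskip

The usual deduction from the Height Theorem now gives polynomial bounds.

\begin{corollary}\label{kurosh}
Let $A$ be as in Theorem \ref{ring} and let $d$ be a positive integer.

(i) Suppose that, whenever $u$ is the value of a non-empty word of length less than $n$, the power $u^d$ is a $K$-linear combination of $u,u^2,\ldots,u^{d-1}$. Then $A$ is spanned by the values of words of length less than $dnH$.

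(ii) If $u^d=0$ for all such $u$ then $A^m=0$ for every $m\geq dnH$.
\end{corollary}

\begin{proof}
A word of length at least $dnH$ and height less than $H$ has a factor which is the $d$th power of a non-empty word of length less than $n$. In case (i) its value is a linear combination of the values of shorter words, and in case (ii) its value is zero. Both statements now follow from Theorem \ref{ring}, the first by induction on length.
\end{proof}

\begin{example}
Let $A$ be a ring with $l$ generators in which $y^n=0$ for all $y$. Taking the alternating sum of the elements $(\sum_{i\in S}y_i)^n$, over the subsets $S$ of $\{1,\ldots,n\}$, we see that $A$ satisfies (\ref{id}) with every $\alpha_\sigma=-1$. Hence $A^m=0$ for $m\geq 2000\,l\,n^7\log_2n$.

The growth of this nilpotency index is the subject of the question of Zelmanov which was answered in \cite{BK} with a bound $l\,n^{O(\log n)}$. For algebras over an infinite field the bounds of \cite{Raz} and \cite{Domokos} are smaller than ours. The present bound needs no assumption on the base ring.
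\end{example}

\bigskip

\noindent{\bf Lower Bounds}

\bigskip

We end by recalling the known lower bound. Let $l\geq 2$ and $r=\lfloor n/2\rfloor$. The algebra generated by $l$ generic $r\times r$ matrices over an infinite field satisfies an identity of the form (\ref{id}), by the Amitsur-Levitzki Theorem. Its Gelfand-Kirillov dimension is $(l-1)r^2+1$, by a theorem of Procesi; see \cite{DF} for both results. The number of words of length at most $m$ and height at most $h$ is $O(m^h)$ as $m\to\infty$, so the height is at least the Gelfand-Kirillov dimension. Together with Theorem \ref{ring} this gives
$$(l-1)\lfloor n/2\rfloor^2+1\ \leq\ H(l,n)\ <\ 2000\,l\,n^5\log_2 n.$$
Thus the dependence on $l$ in our bound is of the right order. The exponent of $n$ lies between $2$ and $5$, and we have not determined it.

\end{document}
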